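\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Sect}{\mathrm{Sect}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\sn}{\mathrm{sn}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}

\title{PPW inequalities for all eigenvalues of Hadamard domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Dirichlet eigenvalues of any bounded domain in any Hadamard $n$-manifold satisfy $\lambda_{m+1}/\lambda_m \leq 1 + 2/\sqrt{n} + 2/n$ for every $m$. The same holds on minimal submanifolds. We also bound $\sqrt{\lambda_{m+1}} - \sqrt{\lambda_m}$ by $\sqrt{\lambda_1}$, up to a logarithm, and for $m \leq 4$ we obtain the sharp Payne-Polya-Weinberger inequality. None of the estimates involves a lower curvature bound or the diameter of the domain.
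\end{abstract}

\maketitle

\section{Introduction}

Let $\lambda_1 < \lambda_2 \leq \lambda_3 \leq \cdots$ be the Dirichlet eigenvalues of a bounded domain. In flat space consecutive eigenvalues cannot be far apart, whatever the shape of the domain. This was discovered by Payne, Polya and Weinberger.

\begin{theorem}[PPW inequality, \cite{ppw}, \cite{thompson}]\label{theorem:flat}
For every bounded domain in $\bR^n$ and every $m$, we have $\lambda_{m+1}/\lambda_m \leq 1 + 4/n$.
\end{theorem}

The PPW conjecture asserts that the best constant is $\Lambda_n$, the value of $\lambda_2/\lambda_1$ on a Euclidean ball. Ashbaugh-Benguria proved this for $m = 1$ \cite{ab} and $m \leq 3$ \cite{ab-higher}. Recently Song-Zhang \cite{song-zhang} settled $m = 4$, and Huang-Song-Zhou-Zou \cite{hszz} settled all $m$ in the plane.

The natural curved setting for these questions is a Hadamard manifold, that is, a complete simply-connected $M$ with $\Sect_M \leq 0$. Write $N(k)$ for the spaceform of curvature $k \leq 0$, and $\sn_k$ for the solution of $y'' + ky = 0$ with $y(0) = 0$, $y'(0) = 1$. For $m = 1$ the sharp inequality in $N(k)$ is due to Benguria-Linde \cite{benguria-linde}, and Edelen treated variable curvature.

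\begin{theorem}[\cite{edelen}]\label{theorem:edelen}
Let $M^n$ be Hadamard, with $\Sect_M \leq k \leq 0$, and with isoperimetric profile at least $\alpha$ times that of $N(k)$, where $0 < \alpha \leq 1$. Suppose $\Ric \geq (n-1)K$ on the convex hull of a bounded domain $\Omega$. If $B \subset N(k)$ is a ball with $\lambda_1(B) = \alpha^{-2}\lambda_1(\Omega)$, then
\[
\lambda_2(\Omega) - \lambda_1(\Omega) \leq \left( \frac{\sn_K(\diam\,\Omega)}{\sn_k(\diam\,\Omega)} \right)^{2n-2} (\lambda_2(B) - \lambda_1(B)).
\]
\end{theorem}

The recently announced proof of the Cartan-Hadamard conjecture \cite{openai} allows $\alpha = 1$, but leaves the factor involving $K$ and the diameter. Edelen asked whether these two quantities are needed.

The same difficulty occurs for higher eigenvalues. The proof of Theorem \ref{theorem:flat} commutes $\Delta$ with the coordinate functions. In a curved space this produces Laplacians of coordinates, which an upper curvature bound does not control. The extensions known to us therefore use a symmetry, an embedding, or a lower curvature bound; see \cite{harrell-michel}, \cite{cheng-yang}, \cite{chen-zheng-lu}.

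In this paper we show that non-positive curvature alone suffices, for every eigenvalue. Throughout, $n \geq 2$ and domains are connected.

\begin{theorem}\label{theorem:ratio}
Let $\Omega$ be a bounded domain in a Hadamard manifold of dimension $n$. More generally, let $\Omega$ be a precompact domain in an $n$-manifold minimally immersed in a Hadamard manifold of any dimension. Then for every $m \geq 1$,
\[
\frac{\lambda_{m+1}(\Omega)}{\lambda_m(\Omega)} \leq 1 + \frac{2}{\sqrt{n}} + \frac{2}{n}.
\]
\end{theorem}

High in the spectrum the gaps should be much smaller. Chen-Zheng-Yang \cite{chen-zheng-yang} conjectured a bound of order $m^{1/n}$ for $\lambda_{m+1} - \lambda_m$, and studied it in Euclidean space, hyperbolic space, and under pinched negative curvature. By Weyl's law this order amounts to a bound on the gaps between the frequencies $\sqrt{\lambda_m}$. We obtain such a bound up to a logarithm, uniformly over all Hadamard manifolds of all dimensions.

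\begin{theorem}\label{theorem:gap}
Let $\Omega$ be a bounded domain in a Hadamard manifold. Then for every $m \geq 1$,
\[
\sqrt{\lambda_{m+1}} - \sqrt{\lambda_m} \leq \sqrt{\lambda_1} \left( 14 + 4 \log \frac{\lambda_m}{\lambda_1} \right).
\]
\end{theorem}

Low in the spectrum we obtain the sharp constant, in the full range of indices covered by \cite{ab}, \cite{ab-higher}, \cite{song-zhang}.

\begin{theorem}\label{theorem:sharp}
Let $\Omega$ be a bounded domain in a Hadamard manifold $M^n$ with $\Sect_M \leq k \leq 0$, and let $1 \leq m \leq 4$. If $B \subset N^n(k)$ is a geodesic ball with $\lambda_1(B) = \lambda_m(\Omega)$, then
\[
\lambda_{m+1}(\Omega) \leq \lambda_2(B).
\]
\end{theorem}

The ball $B$ exists because $\lambda_1(\Omega) > (n-1)^2|k|/4$, by \cite{mckean} and strict domain monotonicity. The bound is approached by $m$ copies of $B$ joined with thin tubes. Together the last two Theorems give the PPW conjecture at both ends of the spectrum.

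\begin{corollary}\label{cor:ends}
There is an absolute constant $C$ with the following property. If $\Omega$ is a bounded domain in a Hadamard $n$-manifold, and either $m \leq 4$ or $\lambda_m \geq C (n \log n)^2 \lambda_1$, then $\lambda_{m+1}/\lambda_m \leq \Lambda_n$.
\end{corollary}

\begin{remark}
We do not prove the PPW conjecture for the remaining indices. The constant in Theorem \ref{theorem:ratio} tends to $1$ as $n \to \infty$, but more slowly than $1 + 4/n$, and we do not expect it to be sharp. We also do not know whether the logarithm in Theorem \ref{theorem:gap} can be removed.
\end{remark}

Our proof of Theorem \ref{theorem:ratio} differentiates the normal coordinates only once. We take a spinor-valued combination of the first $m$ eigenfunctions, and Clifford multiply it by the position vector from a point $p$. Bott periodicity lets us choose $p$ and the combination so that the product is orthogonal to all $m$ eigenfunctions. This is a version of Weinberger's center of mass argument \cite{weinberger}. In $\bR^2$ it is the winding number argument of \cite{hszz}, and the same topology underlies the Clifford spectrum of a tuple of matrices (see \cite{loring}). Clifford multiplication creates an error term, but this involves only the rotation of the spinor, while the uncertainty principle needs only its length.

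For Theorem \ref{theorem:gap} we multiply the first eigenfunction by a radial wave, a device familiar from the study of essential spectra \cite{donnelly}. The error contains the mean curvature of distance spheres, which has no a priori upper bound. We control it with a Hardy inequality derived from the Riccati equation (Lemma \ref{lemma:hardy}).

Theorem \ref{theorem:sharp} follows the strategy of \cite{song-zhang}. Their Euclidean energy identity, which builds on Li-Tang-Zhang \cite{li-tang-zhang}, becomes an inequality in the right direction under an upper curvature bound. It replaces the symmetrization used in \cite{edelen}.

\section{Preliminaries}

Fix a Hadamard manifold $M$ of dimension $d$, and a point $o \in M$. Since $M$ is contractible it has a global orthonormal frame, which we use to identify each $T_pM$ with $\bR^d$. Given $p \in M$, write
\[
X_p = \exp_p^{-1} : M \to \bR^d, \qquad r = r_p = |X_p| = \dist(p, \cdot).
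\]

\begin{prop}\label{prop:comparison}
Suppose $\Sect_M \leq k \leq 0$.
\begin{enumerate}
\item[A)] $X_p$ is $1$-Lipschitz, and $|\nabla (X_p/r)|^2 \leq (d-1)/\sn_k(r)^2$.
\item[B)] On a minimally immersed $n$-manifold, $\Delta r^2 \geq 2n$.
\item[C)] On $M \setminus \{p\}$, the function $H = \Delta r$ satisfies
\[
H \geq H_k := (d-1)\frac{\sn_k'(r)}{\sn_k(r)} > 0, \qquad \partial_r H \geq -H^2 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Part A) is Rauch's theorem. Hessian comparison gives $H \geq H_k$ and $\nabla^2 r^2 \geq 2 g_M$, and tracing the latter over the tangent planes gives B). Since $\nabla^2 r \geq 0$ we have $|\nabla^2 r|^2 \leq H^2$, and hence
\[
\partial_r H = -|\nabla^2 r|^2 - \Ric(\partial_r, \partial_r) \geq -H^2. \qedhere
\]
\end{proof}

For $p \in \partial B_\rho(o)$ let $\nu(p) = X_p(o)/\rho$ be the inward unit normal. The map $\nu : \partial B_\rho(o) \to S^{d-1}$ has degree $\pm 1$, as one sees by shrinking $\rho$ to $0$. By A), on any fixed compact set we have
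\begin{equation}\label{eqn:far}
X_p/r_p - \nu(p) \to 0 \text{ in $C^1$, \quad as $\dist(o, p) \to \infty$.}
\end{equation}

Let $u_1, u_2, \ldots$ be real orthonormal eigenfunctions of $\Omega$, with $u_1 > 0$. Write $E = \spn(u_1, \ldots, u_m)$, and let $\Pi$ be the $L^2$ projection onto $E$. Integrals are over $\Omega$, and $\|\cdot\|$ is the $L^2$ norm. On $H^1_0(\Omega)$ define
\[
q_t(u, v) = \int \langle \nabla u, \nabla v \rangle - t \langle u, v \rangle, \qquad q_t(u) = q_t(u,u).
\]
We apply $\Pi$ and $q_t$ to vector-valued functions componentwise. Expanding in eigenfunctions gives
\begin{equation}\label{eqn:signs}
q_{\lambda_m}(u) \leq 0 \text{ if $\Pi u = u$}, \qquad q_{\lambda_{m+1}}(u) \geq 0 \text{ if $\Pi u = 0$}.
\end{equation}

We need Bott periodicity in the following form. Here $U$ is the stable unitary group.

\begin{theorem}[\cite{abs}]\label{theorem:bott}
Let $d$ be even, and $l = 2^{d/2-1}$. There is a real-linear map $c$ from $\bR^d$ to the complex $l \times l$ matrices, with
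\begin{equation}\label{eqn:clifford}
c(x)^* c(x) = |x|^2 I,
\end{equation}
whose restriction to $S^{d-1}$ generates $\pi_{d-1}(U) \cong \mathbb{Z}$.
\end{theorem}

The map $c$ is Clifford multiplication between the two half-spin representations. Recall that block sum of matrices induces addition in $\pi_{d-1}(U)$.

\section{Heisenberg, Hardy and the model ball}

We prove one integral inequality for each Theorem. The first is the usual uncertainty principle.

\begin{lemma}[Heisenberg]\label{lemma:heisenberg}
Let $\Omega$ be as in Theorem \ref{theorem:ratio}. For any $p \in M$ and $v \in H^1_0(\Omega)$,
\[
n \|v\|^2 \leq 2 \|\nabla v\| \, \| r v \nabla r \|,
\]
where gradients are taken along $\Omega$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:comparison} B), $2n \int v^2 \leq \int v^2 \Delta r^2 = -4 \int r v \nabla r \cdot \nabla v$.
\end{proof}

For the rest of this section $d = n$, so that $\Omega$ is a domain in $M$.

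\begin{lemma}[Hardy]\label{lemma:hardy}
Take $p \notin \overline{\Omega}$, and let $H = \Delta r_p$. Let $u \in H^1_0(\Omega)$ satisfy $\|u\| = 1$ and $\|\nabla u\| = \mu$. For $\kappa \geq \mu$ put $L = \log(1 + \kappa/\mu)$. Then
\[
\int \frac{\kappa H^2}{\kappa + H} u^2 \leq \left( 8L^2 + \frac{1}{2} \right) \mu^2 .
\]
\end{lemma}

\begin{proof}
Write $W = \kappa H^2/(\kappa + H)$ and $I = \int W u^2$. Let $\phi(t) = t \log(1 + \kappa/t)$, so that
\[
\phi'(t) = \log(1 + \kappa/t) - \frac{\kappa}{\kappa + t} \geq 0.
\]
By Proposition \ref{prop:comparison} C),
\[
\mathrm{div}(\phi(H) \nabla r) = \phi'(H) \partial_r H + H\phi(H) \geq H \phi(H) - H^2 \phi'(H) = W.
\]
Multiplying by $u^2$ and integrating by parts, we get $I \leq 2\mu \|\phi(H) u\|$.

We claim that $\phi(H)^2 \leq L^2 (2W + \mu^2)$. Where $H \leq \mu$ we have $\phi(H) \leq \phi(\mu) = \mu L$. Where $H \geq \mu$, put $x = \kappa/H \leq \kappa/\mu$. Then
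\[
\frac{\phi(H)^2}{W} = \log(1+x) \cdot \frac{(1+x)\log(1+x)}{x} \leq \left(1 + \frac{\mu}{\kappa}\right) L^2 \leq 2L^2,
\]
since both factors increase with $x$. This proves the claim.

Therefore $I^2 \leq 4\mu^2 L^2 (2I + \mu^2)$, and so
\[
I \leq \mu^2 \left( 4L^2 + \sqrt{16L^4 + 4L^2} \right) \leq \mu^2 \left( 8L^2 + \frac12 \right). \qedhere
\]
\end{proof}

Now suppose $\Sect_M \leq k \leq 0$. Let $B \subset N(k)$ be a ball of radius $R$, and write $a = \lambda_1(B)$, $b = \lambda_2(B)$. Let $z(r)$ be the first eigenfunction of $B$, which is positive and decreasing. The eigenvalue $b$ has eigenfunctions of the form $J(r)$ times a spherical harmonic of degree one, with $J > 0$ on $(0,R)$ (see \cite{ab}, \cite{benguria-linde}).

Both $z$ and $J$ have simple zeros at $R$. So $g = J/z$ is smooth on $[0,R]$, and we can normalize $g(R) = 1$. Put
\[
\eta = -z'/z \geq 0, \qquad V = \frac{n-1}{\sn_k^2} - (b - a).
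\]
The equations for $z$ and $J$ become
\begin{equation}\label{eqn:odes}
\eta' + H_k \eta = a + \eta^2, \qquad g'' + (H_k - 2\eta) g' = V g.
\end{equation}
Since $\eta \to \infty$ at $R$, the second equation forces $g'(R) = 0$.

The function $\sn_k^{n-1} z^2 g'$ vanishes at $0$ and $R$, and has derivative $\sn_k^{n-1} z^2 g V$. As $V$ is strictly decreasing, it must change sign inside $(0,R)$. It follows that $g' > 0$ on $(0,R)$, and $V < 0$ on $[R, \infty)$.

Extend $g$ by $1$ for $r \geq R$, and define
\[
P_p = g(r_p) X_p / r_p : M \to \bR^n.
\]
This map is $C^1$, jointly in $p$ and the point of $M$.

\begin{lemma}\label{lemma:ball}
For any $p \in M$ and $v \in H^1_0(\Omega)$, we have $q_b(P_p v) \leq q_a(v)$.
\end{lemma}

\begin{proof}
Let $w = 1 - g^2 \geq 0$, which vanishes to second order at $R$. We interpret $w\eta$ and $w\eta^2$ as zero for $r \geq R$. By Proposition \ref{prop:comparison} A),
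\[
q_b(P_p v) - q_a(v) \leq \int -w |\nabla v|^2 + g g' \partial_r (v^2) + (g'^2 + V g^2 + a w) v^2 .
\]
Since $-w|\nabla v|^2 \leq w \eta \, \partial_r(v^2) + w \eta^2 v^2$, the right side is at most $\int Z \partial_r(v^2) + G v^2$, where
\[
Z = g g' + w\eta, \qquad G = g'^2 + V g^2 + w(a + \eta^2).
\]
The function $Z$ is Lipschitz and non-negative, and vanishes at $0$ and on $[R, \infty)$. Hence
\[
\int Z \partial_r(v^2) = -\int (Z' + HZ) v^2 \leq -\int (Z' + H_k Z) v^2 .
\]
On $(0,R)$, equations \eqref{eqn:odes} give $Z' + H_k Z = G$. For $r > R$ we have $Z = 0$ and $G = V < 0$.
\end{proof}

\section{Proof of Theorems}

We start with Theorem \ref{theorem:ratio}. Replacing $M$ by $M \times \bR$ if necessary, we can assume $d$ is even, since $\Omega$ remains minimally immersed. Take $c$ and $l$ from Theorem \ref{theorem:bott}. Given a constant $s > 0$, write
\[
\omega = \omega_p = \sqrt{s^2 + r_p^2}.
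\]

\begin{lemma}\label{lemma:base-point}
There is a point $p \in M$, and a non-zero $\psi \in E \otimes \bC^l$, so that
\[
\Pi \left( \omega_p^{-1} c(X_p) \psi \right) = 0.
\]
\end{lemma}

\begin{proof}
The left side defines an endomorphism $T(p)$ of $E \otimes \bC^l \cong \bC^{ml}$, depending continuously on $p$. By \eqref{eqn:far}, if $\rho$ is large then on $\partial B_\rho(o)$ the map $T(p)$ is within operator norm $1/2$ of the unitary matrix $I_E \otimes c(\nu(p))$. The segment joining the two consists of invertible matrices.

Now $I_E \otimes c(\nu)$ is a block sum of $m$ copies of $c(\nu)$, and $\nu$ has degree $\pm 1$. So $T|_{\partial B_\rho(o)}$ represents $\pm m \neq 0$ in $\pi_{d-1}(U)$, and cannot extend to a map from the ball into $GL_{ml}(\bC)$. Hence some $T(p)$ has a kernel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:ratio}]
Write $a = \lambda_m$, $b = \lambda_{m+1}$, and $\gamma = b - a$. Fix $s$ by the condition
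\[
a s^2 = n^{3/2}.
\]
We must show $\gamma s^2 \leq 2n + 2\sqrt{n}$, so we can assume $\gamma s^2 > n$.

Take $p$ and $\psi$ from Lemma \ref{lemma:base-point}. Put $X = X_p$, $\varphi = \psi/\omega$ and $v = |\varphi|$, and normalize $\|v\| = 1$. Both $\omega\varphi$ and $c(X)\varphi$ have components in $H^1_0(\Omega)$, so \eqref{eqn:signs} gives
\begin{equation}\label{eqn:start}
0 \leq q_b(c(X)\varphi) - q_a(\omega\varphi).
\end{equation}

We calculate the integrand at a point where $r > 0$. Choose an orthonormal basis $e_1, \ldots, e_n$ of the tangent space to $\Omega$. Let $X_i = dX(e_i)$, and let $X_i^\perp$ be the part of $X_i$ orthogonal to $X$. By Proposition \ref{prop:comparison} A),
\[
\sum_i |X_i|^2 \leq n, \qquad \sum_i |X_i^\perp|^2 \leq n - |\nabla r|^2 .
\]
From \eqref{eqn:clifford} and its polarization we have
\[
c(X)^* c(X_i) = \tfrac12 e_i(r^2) I + A_i, \qquad A_i := c(X)^* c(X_i^\perp),
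\]
where $A_i$ is skew-Hermitian, and $|A_i \varphi| = r |X_i^\perp| v$. Therefore
\begin{align*}
|\nabla (c(X)\varphi)|^2 &\leq r^2 |\nabla \varphi|^2 + \tfrac12 \nabla r^2 \cdot \nabla v^2 + n v^2 + 2 \sum_i \mathrm{Re} \langle e_i \varphi, A_i \varphi \rangle, \\
|\nabla (\omega \varphi)|^2 &\geq (s^2 + r^2) |\nabla \varphi|^2 + \tfrac12 \nabla r^2 \cdot \nabla v^2 .
\end{align*}

Let $\nabla^\perp \varphi$ be the part of $\nabla\varphi$ orthogonal to $\varphi$, with respect to the real inner product of $\bC^l$. Then $|\nabla \varphi|^2 = |\nabla v|^2 + |\nabla^\perp \varphi|^2$ almost everywhere. Each $A_i\varphi$ is orthogonal to $\varphi$ in this sense, and so
\[
2 \sum_i \mathrm{Re} \langle e_i \varphi, A_i \varphi \rangle \leq s^2 |\nabla^\perp \varphi|^2 + \frac{r^2}{s^2} (n - |\nabla r|^2) v^2 .
\]
When we substitute these estimates into \eqref{eqn:start}, the terms in $\nabla^\perp\varphi$ cancel. What remains is
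\[
s^2 \|\nabla v\|^2 + \frac{1}{s^2} \int (\gamma s^2 - n + |\nabla r|^2) r^2 v^2 \leq n + a s^2 .
\]

Since $|\nabla r| \leq 1$ and $\gamma s^2 > n$, the bracket is at least $(\gamma s^2 - n + 1)|\nabla r|^2$. By Lemma \ref{lemma:heisenberg} and the arithmetic-geometric mean inequality,
\[
n \sqrt{\gamma s^2 - n + 1} \leq 2 \sqrt{\gamma s^2 - n + 1} \, \|\nabla v\| \, \|r v \nabla r\| \leq n + n^{3/2}.
\]
Thus $\gamma s^2 \leq n - 1 + (1 + \sqrt{n})^2 = 2n + 2\sqrt{n}$.
\end{proof}

From now on $\Omega$ is a domain in $M^n$.

\begin{proof}[Proof of Theorem \ref{theorem:gap}]
Write $\mu_j = \sqrt{\lambda_j}$ and $\mu = \mu_1$, and set
\[
\kappa = \frac{\mu_m + \mu_{m+1}}{2}, \qquad \theta = \sqrt{\kappa^2 - \mu^2}, \qquad L = \log(1 + \kappa/\mu).
\]
Take $p \notin \overline\Omega$, and let $\Psi = e^{i\theta r} u_1 \in H^1_0(\Omega; \bC)$. We have
\begin{equation}\label{eqn:wave}
(-\Delta - \kappa^2) \Psi = -i\theta e^{i\theta r} (2 \partial_r u_1 + H u_1).
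\end{equation}

Expand $\Psi = \sum_j \alpha_j u_j$, where $\sum_j |\alpha_j|^2 = 1$, and define the test function
\[
\xi = \sum_j \frac{\mathrm{sgn}(\mu_j - \kappa)}{\mu_j + \kappa} \alpha_j u_j .
\]
Then $\xi \in H^1_0(\Omega;\bC)$, with $\kappa^2 \|\xi\|^2 + \|\nabla \xi\|^2 \leq 1$, and
\[
q_{\kappa^2}(\Psi, \xi) = \sum_j |\mu_j - \kappa| |\alpha_j|^2 \geq \frac{\mu_{m+1} - \mu_m}{2}.
\]

Integration by parts gives $\int H |\xi|^2 \leq 2\|\xi\| \|\nabla \xi\|$. Hence
\[
\kappa^2 \int \frac{\kappa + H}{\kappa} |\xi|^2 \leq \kappa^2 \|\xi\|^2 + 2\kappa \|\xi\| \|\nabla\xi\| \leq 2.
\]
Using \eqref{eqn:wave} and $\theta \leq \kappa$, then Cauchy-Schwarz, then Lemma \ref{lemma:hardy}, we obtain
\begin{align*}
q_{\kappa^2}(\Psi, \xi)
&\leq 2\kappa\mu \|\xi\| + \kappa \int H u_1 |\xi| \\
&\leq 2\mu + \left( 2 \int \frac{\kappa H^2}{\kappa + H} u_1^2 \right)^{1/2} \\
&\leq 2\mu + \mu \sqrt{16L^2 + 1} \leq \mu(3 + 4L).
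\end{align*}

So $\mu_{m+1} - \mu_m \leq \mu(6 + 8L)$. By Theorem \ref{theorem:ratio} we have $\mu_{m+1} \leq 2\mu_m$, and therefore
\[
L \leq \log \frac{5\mu_m}{2\mu} \leq 1 + \frac12 \log \frac{\lambda_m}{\lambda_1}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:sharp}]
Let $a = \lambda_1(B) = \lambda_m(\Omega)$ and $b = \lambda_2(B)$. Assume that $\lambda_{m+1}(\Omega) > b$. Fix $t \in (b, \lambda_{m+1}(\Omega))$, and write $q = q_t$. Call a subspace of $H^1_0(\Omega)$ \emph{negative} if $q$ is negative definite on it. By \eqref{eqn:signs}, $\Pi$ is injective on any negative subspace, which therefore has dimension at most $m$.

We claim that every $v \neq 0$ with $q_a(v) \leq 0$ has the property
\[
(\star) \quad \text{for some Lipschitz $f$, $\spn(v, fv)$ is a negative $2$-plane.}
\]
To see this, consider the continuous map $Y(p) = q(P_p v, v) \in \bR^n$, defined componentwise. By \eqref{eqn:far}, $Y(p) - q(v)\nu(p) \to 0$ as $p \to \infty$. Since $q(v) < 0$ and $\nu$ has non-zero degree, $Y$ vanishes at some $p$. There Lemma \ref{lemma:ball} gives
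\[
q(P_p v) \leq q_a(v) - (t - b)\|g v\|^2 < 0.
\]
So some component $f$ of $P_p$ has $q(fv) < 0$ and $q(fv, v) = 0$. This proves the claim.

If $m = 1$, then $v = u_1$ gives a contradiction. For the other cases write $u = u^+ - u^-$ for the positive and negative parts of a function, and note that $q(f u^+, h u^-) = 0$ for all Lipschitz $f$, $h$. If $m = 2$ or $3$, then applying $(\star)$ to $u_2^+$ and $u_2^-$ produces a negative subspace of dimension $4$, again a contradiction.

Suppose $m = 4$. We construct a plane bundle with non-zero Euler number, and then find a line field in it. Let $S$ be the unit $3$-sphere of $E$. The function
\[
D(u) = q_a(u^+) - q_a(u^-)
\]
is continuous on $S$, and $D(u_1) < 0 < D(-u_1)$. If $D(u) = 0$, then $q_a(u^\pm) = \frac12 q_a(u) \leq 0$. Moreover neither $u^+$ nor $u^-$ is zero. Otherwise $q_a(u) = 0$, and $u$ would be an eigenfunction of one sign with eigenvalue $a > \lambda_1$.

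Thus $\{D = 0\}$ lies in the open set $O \subset S$ on which both $u^+$ and $u^-$ satisfy $(\star)$. By taking a regular level set of a smooth approximation to $D$, we find a closed oriented surface $\Gamma \subset O$, bounding a region which contains $u_1$ but not $-u_1$. The projection $\pi : \Gamma \to S^2 = S \cap u_1^\perp$ along meridians has degree $\pm 1$.

For $u \in \Gamma$ put $F_u = E/\spn(\Pi u^+, \Pi u^-)$. The matrix of $L^2$ products of $u_1, u$ with $\Pi u^+, \Pi u^-$ is
\[
\begin{pmatrix} \int u_1 u^+ & \int u_1 u^- \\ \|u^+\|^2 & -\|u^-\|^2 \end{pmatrix},
\]
which has negative determinant. Hence $E \cap \{u_1, u\}^\perp = T_{\pi(u)}S^2$ maps isomorphically onto $F_u$. So $F \cong \pi^* TS^2$ is a plane bundle over $\Gamma$ with Euler number $\pm 2$.

Now let
\[
W_u = \{ f u^+ : \text{$f$ is Lipschitz}, \ q(fu^+, u^+) = 0 \}.
\]
By $(\star)$ there is a $\zeta_0 \in W_u$ with $q(\zeta_0) = -1$. But $W_u$ contains no negative $2$-plane, since together with $u^+$ and the plane supplied by $u^-$ this would span a negative subspace of dimension $5$. So $q \geq 0$ on the $q$-orthogonal complement of $\zeta_0$ in $W_u$, and
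\[
C_u := W_u \cap \{q < 0\} = \{ \tau\zeta_0 + \zeta : \zeta \in W_u, \ q(\zeta, \zeta_0) = 0, \ |\tau| > \sqrt{q(\zeta)} \}
\]
is a union of two opposite convex cones. The $q$-product of two elements of $C_u$ is negative if they lie in the same cone, and positive otherwise. Every $\zeta \in C_u$ has non-zero image in $F_u$, because $\spn(u^+, u^-, \zeta)$ is negative.

Near any point of $\Gamma$, a fixed $f$ from $(\star)$ gives a continuous local section
\[
u \mapsto fu^+ - \frac{q(fu^+, u^+)}{q(u^+)} u^+ \in C_u .
\]
Take finitely many such sections $\zeta_j$ covering $\Gamma$, and a subordinate partition of unity $\chi_j$. At each $u$, form $\sum_j \pm\chi_j(u) \zeta_j(u)$, with signs chosen so that all non-zero terms lie in the same cone. The sum lies in $C_u$, and is well-defined and continuous up to an overall sign.

Its image spans a line subbundle of $F$. On a double cover of $\Gamma$ the bundle $F$ then has a nowhere-zero section, so its Euler number vanishes. This is a contradiction.
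\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ends}]
If $m \leq 4$, use Theorem \ref{theorem:sharp} with $k = 0$. For the other case, consider the Euclidean unit ball. It has $\lambda_2 - \lambda_1 > n - 1$, since $V(1) < 0$, and $\lambda_1 \leq n(n+4)/2$, by testing with $1 - r^2$. Hence $\Lambda_n \geq 1 + \frac{1}{3n}$.

Let $T = \lambda_m(\Omega)/\lambda_1(\Omega)$. If $T \geq C(n\log n)^2$ with $C$ large, then Theorem \ref{theorem:gap} gives
\[
\sqrt{\frac{\lambda_{m+1}}{\lambda_m}} \leq 1 + \frac{14 + 4\log T}{\sqrt{T}} \leq 1 + \frac{1}{8n} \leq \sqrt{\Lambda_n}. \qedhere
\]
\end{proof}

\end{document}
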